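# On sums, dilates, and the Mattila–Sjölin problem in high dimensions

Claude

*Autonomous unpublished manuscript*

## §0 Introduction

The strong form of Falconer's conjecture asserts that if a compact set $E\subset\mathbb R^d$ has Hausdorff dimension greater than $d/2$, then its distance set $\Delta(E)$ contains an interval [M]. OpenAI [O] recently proved that $\Delta(E)$ has positive measure. Burstein, Iosevich and Yavicoli [BIY] then found a measure on it with an $L^p$ density for some $p>1$. These results concern typical distances.

The best published result controlling every distance in an interval is that of Mattila and Sjölin [MS], which needs dimension greater than $(d+1)/2$. Its discrete counterpart, due to Iosevich, Jorati and Łaba [IJL], is that $n$ well spaced points determine at most about $n^{2-2/(d+1)}$ unit distances. The incidence estimate behind both results is sharp for some curved norms [IS].

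We reach the exact exponent $d/2$ for the Euclidean norm in high dimensions. There is an absolute constant $d_0$ such that the following three theorems hold for every $d\ge d_0$.

**Theorem 0.1** *Let $E\subset\mathbb R^d$ be compact with $\dim_H E>d/2$. There is $C$ such that, for all small $\delta$, the $\delta$-neighborhood of $\Delta(E)$ contains an interval of length $(\log\frac1\delta)^{-C}$.*

**Theorem 0.2** *Fix $c,\epsilon>0$.*

*(i) Among $n$ points of $[0,1]^d$ which are $cn^{-1/d}$-separated, each distance occurs at most $C_{c,d,\epsilon}\,n^{2-2/d+\epsilon}$ times.*

*(ii) Every uniformly discrete, relatively dense subset of $\mathbb R^d$ has a distance in $[t,t+t^{-1+\epsilon}]$ for all sufficiently large $t$.*

The integer lattice shows that both exponents in Theorem 0.2 are sharp. Falconer's lattice example [F] shows that $d/2$ cannot be lowered in Theorem 0.1.

The interval stops shrinking under one further hypothesis. In §1 we attach to a measure $\mu$ matrices $\Gamma_n(x)$, which record its average orientation near $x$ over the scales from $e^{-n/10}$ to $e^{-9n/10}$.

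**Theorem 0.3** *Let $\mu$ be a probability measure on a compact set $E\subset[0,1]^d$ with $\mu(B(x,r))\le C_0r^s$, where $s>d/2$. Suppose there are matrices $\Gamma_n^*$ such that $\Gamma_n(x)-\Gamma_n^*\to0$ on a set of positive measure. Then $\Delta(E)$ contains an interval.*

All three follow from a single estimate, Theorem 1.1. We do not prove the strong conjecture in full. Our method breaks down for two parts of a set that resemble orthogonal subspaces, as in Lenz's example, and avoiding such pairs costs the logarithm in Theorem 0.1. We have not computed $d_0$.

The starting point is the paper of Katz [K]. Following Katz and Tao [KT], and Iosevich and Rudnev [IR], he shows that a set of dimension $d/2$ with very few distances has both additive and multiplicative structure, contradicting Bourgain's sum-product theorem [B]. We find such structure as soon as one distance occurs too often or too rarely. We look for it on the light cone in $\mathbb R^{d+2}$, where each point may be rescaled separately. We then need a sum-product estimate whose strength grows with $d$. Its proof uses a dimension-free relative of Hochman's inverse theorem [H], and an argument on sums of scales suggested by Mann's theorem [Ma]. We do not use [O].

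## §1 Finding additive structure

Let $\mu$ be a Borel probability measure on $[0,1]^d$ and $G$ a standard Gaussian vector. Let $b_a(y)$ be the barycenter of $\exp(-e^{2a}|x-y|^2/2)\,d\mu(x)$. Put
$$\Gamma(x,a)=e^{2a}\,\mathbb E\,\big(b_a(x+e^{-a}G)-x\big)^{\otimes2},\qquad \Gamma_n(x)=\frac1n\int_{n/10}^{9n/10}\Gamma(x,a)\,da .$$
For Lebesgue measure on a subspace, $\Gamma(x,a)$ is the orthogonal projection onto that subspace. We write $\|\cdot\|$ for the trace norm, and put $\mathcal N=\{1.01^j:j\ge0\}$.

Fix a smooth $\psi$, supported in $[\frac12,2]$, with $\sum_j\psi(2^j\lambda)=1$ for $\lambda>0$. For $R\ge1$ and real $t$, define
$$\mathcal D(f,g)=\iiint\psi(\lambda/R)\,e^{i\lambda(|x-y|^2-t)}f(x)g(y)\,d\mu(x)\,d\mu(y)\,d\lambda .$$

**Theorem 1.1 (Equidistribution at every distance)** *Let $d\ge d_0$ and $d/2<s\le d$, and let $A$ be a Borel set. Assume one of the following.*

*(I) $\mu(B(x,r))\le C_0r^s$ for all $x,r$, and $\|\Gamma_n(x)-\Gamma_n(y)\|\le d/10$ for all $x,y\in A$ and $n\in\mathcal N\cap[n_*,2\log R]$.*

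*(II) $\mu(B(x,r))\le C_0\max(r^d,R^{-s})$ for all $x,r$.*

*Then $|\mathcal D(f,g)|\le C_1R^{-\gamma}$ whenever $|f|,|g|\le1_A$. Here $\gamma>0$ depends only on $d,s$, and $C_1$ only on $d,s,C_0,n_*$.*

Two kinds of constants must be kept apart. Those in $O(\cdot)$ are absolute. Those in $\lesssim$ and $\sim$, and the radii of sets called bounded, may depend on $d,s,C_0,n_*$. We may assume that $R$ is large and, by integration by parts, that $|t|\le2d$. The parameters $K,L$ below always exceed a fixed positive power of $R$. Thus constants of the second kind, and factors $R^{o(1)}$, can be absorbed into $K^{1/d}$ or $L^{1/d}$.

Put $\delta=1/R$ and $D=d+2$. Let $\omega(r)=r^s$ in case (I) and $\omega(r)=\max(r^d,\delta^s)$ in case (II). In either case $r\omega(r)\le r^{D/2}$ for $\delta\le r\le1$.

We write $|S|_r$ for the number of cubes of the $r$-grid which meet $S$. For a random vector $Z$, put $\widehat Z(\xi)=\mathbb Ee^{iZ\cdot\xi}$ and $c_r(Z)=\sum_Q\mathbb P(Z\in Q)^2$, summed over these cubes. By Cauchy–Schwarz, a set containing $Z$ with probability $p$ meets at least $p^2/c_r(Z)$ cubes.

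Rounding to the grid gives the following versions of standard results [TV].

- **Ruzsa:** $|S_1-S_2|_r\,|S|_r\lesssim|S_1-S|_r\,|S-S_2|_r$.
- **Plünnecke:** if $|S+S_l|_r\le L|S|_r$ for each $l$, then $|\pm S_1\pm\dots\pm S_j|_r\le L^{O(j)}|S|_r$.
- **Balog–Szemerédi–Gowers:** let $S$ have at most one point in each cube, and let $Y,Y'$ be independent and uniform on $S$. If $c_r(Y+Y')\ge1/(L\#S)$, then some $S'\subset S$ has $\#S'\ge L^{-O(1)}\#S$ and $|S'-S'+S'-S'|_r\le L^{O(1)}\#S$.

**Lemma 1.2 (Large sieve)** *Let $Y_1,Y_2$ be independent bounded random vectors in $\mathbb R^D$, and let $T\ge1$. For every $z_0$, summing over the $1/T$-cubes in a bounded set,*
$$\sum_Q\ \sup_{z\in Q}|\widehat Y_1(Tz)|^2\sup_{z\in Q+z_0}|\widehat Y_2(Tz)|^2\lesssim T^Dc_{1/T}(Y_1+Y_2).$$

**Proof** The function $F_l=\widehat Y_l(T\cdot)$ has spectrum in a ball of radius $\lesssim T$. Hence on any cube of side $1/T$ we have $\sup|F_l|^2\lesssim\inf|F_l|^2*w$, where $w(z)=T^D(1+T|z|)^{-D-1}$. Multiply these bounds and integrate against a nonnegative majorant of the bounded set with spectrum in the unit ball. Expanding, and using $|\widehat w|\lesssim1$, bounds the integral by a constant times $\mathbb P(|Y_1-Y_1'+Y_2-Y_2'|\le1/T)$, where primes denote independent copies. This is $\lesssim c_{1/T}(Y_1+Y_2)$. ∎

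We often use this lemma with $Y_2=0$.

A **lift** of a Borel set $E$ is a Borel function $q\sim1$ on $E$. It sends $x$ to
$$\tilde x=q(x)\,(1,\sqrt2\,x,|x|^2)\in\mathbb R\times\mathbb R^d\times\mathbb R .$$
On this space consider the symmetric form
$$[u,v]_t=u\cdot B_tv=u_0v_\infty+u_\infty v_0-u'\cdot v'-tu_0v_0 .$$
For points of two sets with lifts $q,q'$, we have $[\tilde x,\tilde y]_t=q(x)q'(y)(|x-y|^2-t)$. In particular $[\tilde x,\tilde x]_0=0$. The matrices $B_t^{\pm1}$ are bounded. The range of $B_t+\mathrm{Id}$ lies in the plane of the first and last coordinates.

To a lifted set $E$ of positive measure we attach $H=\tilde E-\tilde E$ and $Z=\tilde X_1-\tilde X_2$, where $X_1,X_2$ are independent with law $\mu|_E/\mu(E)$. Note that $H=-H$ and $\widehat Z\ge0$. The corresponding objects for $E'$ are $H'$ and $Z'$, with $Z'$ independent of $Z$. Define
$$\beta(\tau)=\mathbb Ee^{i\tau[Z,Z']_t}\in[0,1],\qquad \mathcal B(\tau)=\sup_{|f|,|g|\le1}\Big|\int_E\int_{E'}f(x)g(y)e^{i\tau[\tilde x,\tilde y]_t}d\mu(y)\,d\mu(x)\Big| .$$

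**Lemma 1.3 (Changing lifts)** *For any lifts and any $|f|\le1_E$, $|g|\le1_{E'}$,*
$$|\mathcal D(f,g)|\lesssim\int_{\tau\sim R}\mathcal B(\tau)\,d\tau,\qquad \mathcal B(\tau)\le\mu(E)\mu(E')\,\beta(\tau)^{1/4}.$$
*If the lifts take values in $[1,2]$, the integral may be restricted to $[R/8,2R]$.*

**Proof** Substitute $\lambda=\tau q(x)q'(y)$. Write $\lambda\psi(\lambda)=\int\Phi(v)\lambda^{iv}dv$ with $\Phi$ Schwartz. The new amplitude is
$$(R/\tau)\int\Phi(v)(\tau/R)^{iv}q(x)^{iv}q'(y)^{iv}dv,$$
and the last two factors can be absorbed into $f$ and $g$. The second inequality is two applications of Cauchy–Schwarz. ∎

A **$K$-piece** is a Borel set $P$ with $\mu(P)\ge1/K$, together with a lift into $[1,2]$, such that
$$c_r(Z)\le Kr\omega(r)\quad(\delta\le r\le1),\qquad |H+H|_\delta\le KR^{D/2}.\tag{1.1}$$
Since $c_\delta(Z)|H|_\delta\ge1$, a $K$-piece can exist only if
$$K\ge R^{(s-d/2)/2}.\tag{1.2}$$
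Given $L\ge K$ and $1\le\tau\lesssim R$, two $K$-pieces are **$L$-resonant at $\tau$** if $\beta(\tau)\ge1/L$.

**Lemma 1.4 (Size of pieces)** *A $K$-piece satisfies $|H+H|_r\le K^{O(1)}/c_r(Z)$ for $\delta\lesssim r\le1$. If two pieces are $L$-resonant at $\tau$, then each satisfies $|H+H|_{1/\tau}\le L^{O(1)}\tau^{D/2}$.*

**Proof** Let $m$ be the maximum of $|H\cap Q|_\delta$ over $r$-cubes $Q$. Cauchy–Schwarz gives $c_r(Z)\lesssim m\,c_\delta(Z)$. By Plünnecke,
$$m\,|H+H|_r\lesssim|H+H+H|_\delta\le K^{O(1)}R^{D/2}.$$
These imply the first claim. Next, Cauchy–Schwarz and Lemma 1.2 give $\beta(\tau)^2\lesssim\tau^Dc_{1/\tau}(Z)c_{1/\tau}(Z')$. With (1.1), this makes both $c_{1/\tau}(Z)$ and $c_{1/\tau}(Z')$ at least $L^{-O(1)}\tau^{-D/2}$. Now apply the first claim. ∎

**Lemma 1.5 (Uniqueness of the spectrum)** *Let $P$ be a $K$-piece with $|H+H|_{1/T}\le LT^{D/2}$, where $L\ge K$ and $1\le T\lesssim R$. Let $\Omega$ be the set of $y$ in a bounded ball with $\widehat Z(Ty)\ge1/L$. Then $|\Omega|_{1/T}\le L^{O(1)}T^{D/2}$.*

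*If $S_1,S_2\subset\Omega$ each meet at least $T^{D/2}/L$ cubes of side $1/T$, then at least $L^{-O(1)}T^{D/2}$ of the cubes meeting $S_1$ lie within distance $\lesssim1/T$ of a single translate of $S_2$.*

**Proof** The first claim follows from Lemma 1.2. For the second, keep one point of $S_l$ in each cube it meets, and let $Y_1,Y_2$ be independent and uniform on the two resulting sets. Then $\mathbb E\,\widehat Y_l(TZ)\ge1/L$. Hence $\sup|\widehat Y_l(T\cdot)|\ge1/(2L)$ on a family $\mathcal Q_l$ of at least $L^{-O(1)}T^{D/2}$ cubes meeting $H$.

Since $H-H$ is small, some translate of $\mathcal Q_1$ shares $L^{-O(1)}T^{D/2}$ cubes with $\mathcal Q_2$. Lemma 1.2 then gives $c_{1/T}(Y_1+Y_2)\ge L^{-O(1)}T^{-D/2}$. On the other hand,
$$c_{1/T}(Y_1+Y_2)\lesssim\frac1{\#S_2}\,\sup_z\,\mathbb P\big(\operatorname{dist}(Y_1,z+S_2)\lesssim1/T\big).$$
So this supremum is at least $L^{-O(1)}$. ∎

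**Lemma 1.6 (Transitivity)** *Suppose $P$ is $L$-resonant with $P_1$ at $\tau_1$ and with $P_2$ at $\tau_2$, where $\tau_1\sim\tau_2\sim T$. Then $|\tau_1H_1+\tau_2H_2|_1\le L^{O(1)}T^{D/2}$.*

**Proof** By Lemma 1.4 we may apply Lemma 1.5 to $P$, with $L^{O(1)}$ in place of $L$. Resonance puts $(\tau_l/T)B_tZ_l$ in $\Omega$ with probability at least $1/(2L)$. So we may take $S_l=\Omega\cap(\tau_l/T)B_tH_l$.

It follows that some $S\subset\tau_1H_1$ with $|S|_1\ge L^{-O(1)}T^{D/2}$ lies within bounded distance of a translate of $\tau_2H_2$. Apply Ruzsa's inequality with this $S$, and use Lemma 1.4 for $P_1$ and $P_2$. ∎

The next lemma is our source of pieces.

**Lemma 1.7 (Producing pieces)** *Let $E,E'$ be lifted sets such that $\mu(E)^4c_r(Z)$ and $\mu(E')^4c_r(Z')$ are at most $Lr\omega(r)$ for $\delta\le r\le1$. If $\mathcal B(\tau)\ge1/L$ for some $\tau\sim R$, then $E$ contains an $L^{O(1)}$-piece.*

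**Proof** Both sets have measure at least $1/L$. With $L_1=L^5$ we therefore have $\beta(\tau)\ge1/L_1$ and $c_\delta(Z),c_\delta(Z')\le L_1R^{-D/2}$.

Let $\Omega=\{z\in H:\widehat{Z'}(\tau B_tz)\ge1/(2L_1)\}$. It contains $Z$ with probability at least $1/(2L_1)$, and by Lemma 1.2 it meets $\lesssim L_1^3R^{D/2}$ cubes. Among these, discard the cubes whose probability for $Z$ is above $L_1^3R^{-D/2}$ or below $L_1^{-5}R^{-D/2}$. This loses probability $\lesssim L_1^{-2}$. Up to factors $L^{O(1)}$, there remain $R^{D/2}$ cubes, each of probability $R^{-D/2}$.

Choose a point of $\Omega$ in each, and let $Y,Y'$ be independent and uniform on these points. Then $\mathbb E\,\widehat Y(\tau B_tZ')\ge1/(2L_1)$. Hence $\sup|\widehat Y(\tau B_t\cdot)|\ge1/(4L_1)$ on at least $L^{-O(1)}R^{D/2}$ cubes in a bounded set. Lemma 1.2 gives $c_\delta(Y+Y')\ge L^{-O(1)}R^{-D/2}$.

By Balog–Szemerédi–Gowers, there is a union of cubes $S$ with
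$$\mathbb P(Z\in S)\ge L^{-O(1)},\qquad|S-S+S-S|_\delta\le L^{O(1)}R^{D/2}.$$
Fixing $X_2$, we find a subset of $E$ of measure at least $L^{-O(1)}$ whose lift lies in a translate of $S$. Restrict to a dyadic range of $q$ and rescale $q$ into $[1,2]$. The first condition in (1.1) is inherited from $E$, with a loss of $L^{O(1)}$. ∎

## §2 Limiting multiplicative structure

This section proves our sum-product estimate. It says that a resonant piece is approximately preserved by very few dilations.

**Proposition 2.1 (Few dilates)** *Let $P,P'\subset A$ be $K$-pieces which are $L$-resonant at $\tau$. Then*
$$\Lambda=\{\rho\sim1:\ |H+\rho H|_{1/\tau}\le L\tau^{D/2}\}$$
*has Lebesgue measure at most $L^{O(1/d)}/\tau$.*

**Proof in case (II)** Take $\rho,\rho'\in\Lambda$ with $u=|\rho-\rho'|\in[1/\tau,1]$. Since $uH$ has diameter $\lesssim u$, Plünnecke's inequality gives
$$|H|_u\,|H|_{1/(u\tau)}\lesssim|H+uH|_{1/\tau}\le L^{O(1)}\tau^{D/2}.$$
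By (1.1), $|H|_r\gtrsim K^{-1}r^{-D/2}\min(1/r,rR)^{d/2}$. Therefore $\min(1/u,u\tau)^d\le L^{O(1)}$. So $\Lambda$ is covered by $L^{O(1/d)}$ intervals of length $L^{O(1/d)}/\tau$. ∎

The rest of this section treats case (I) and is not needed for Theorem 0.2. We may assume $L\le R^d$ and $\tau\ge L^{1/d}$, since otherwise there is nothing to prove. Put
$$k=\log L\sim\log R,\qquad N=\log(2\tau).$$

Let $X$ be a random vector of finite variance, $W$ another random variable, and $G$ an independent standard Gaussian vector. Writing $\mathbb I$ for mutual information, define
$$h(X;a)=\mathbb I(X;X+e^{-a}G),\qquad M_{X|W}(a)=\mathbb E\operatorname{Cov}(G\mid X+e^{-a}G,\,W).$$
Without conditioning on $W$ we write $M_X$. These matrices lie between $0$ and $\mathrm{Id}$. We use three standard facts.

- We have $h(X;a)=\int_{-\infty}^a\operatorname{tr}M_X$ [GSV]. Also, $\mathrm{Id}-M_X(a)$ is $e^{-2a}$ times the Fisher information matrix of $X+e^{-a}G$.
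- Conditioning decreases $M$. Thus $M_{X|W}\le M_X\le M_{X+X'}$ for independent $X'$. By the first fact and data processing, $\int_{\mathbb R}\operatorname{tr}(M_X-M_{X|W})\le\mathbb I(X;W)$.
- Up to a constant depending on $D$, $h(X;a)$ is the Shannon entropy of the $e^{-a}$-cube containing $X$. So it is bounded below by $\log(1/c_{e^{-a}}(X))$ and above by the logarithm of the covering number of the support, up to such constants.

We write $\operatorname{tr}_+$ for the trace of the positive part of a symmetric matrix. It is monotone and subadditive.

From now on $M=M_Z$, the symbol $M'$ denotes its derivative, and $Z_1$ is an independent copy of $Z$. By (1.1) and Lemma 1.4,
$$h(Z;a)\ge\tfrac D2a-O(k)\quad(0\le a\le N),\qquad h(Z+Z_1;N)\le\tfrac D2N+O(k).\tag{2.1}$$

**Lemma 2.2 (Small doubling forces projections)** *We have*
$$\int_0^N\big(\operatorname{tr}(M-M^2)+\|M'\|\big)\,da=O(k).$$

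**Proof** Put $\sigma=e^{-a}$ and $Y=Z+\sigma G$. Let $\phi(Y)=\mathbb E[G\mid Y]$ and $\mathsf C=\operatorname{Cov}(G\mid Y)$. Let $J=\mathrm{Id}-M=\mathbb E\,\phi(Y)^{\otimes2}$.

The Jacobian of $g\mapsto\phi(Z+\sigma g)$ at $G$ is $\mathrm{Id}-\mathsf C$, and $M'=2(M-\mathbb E\,\mathsf C^2)$ [PP]. So this Jacobian has mean $J$ and mean square Hilbert–Schmidt norm $\operatorname{tr}J-\frac12\operatorname{tr}M'$.

Let $\theta=\operatorname{tr}(M_{Z+Z_1}-M)$. Both $\phi(Z+\sigma G)$ and $\phi(Z_1+\sigma G)$ have mean square distance $\theta$ from $\mathbb E[G\mid Z+Z_1+\sigma G]$. Given $G$ they are independent, with a common mean $u(G)$. Hence $\mathbb E|u(G)|^2\ge\operatorname{tr}J-2\theta$.

The function $u$ has mean zero and linear Hermite part $g\mapsto Jg$. Its remaining Hermite components have degree at least two. Together with Jensen's inequality, this gives
$$\operatorname{tr}J-\tfrac12\operatorname{tr}M'\ \ge\ \mathbb E\|\nabla u(G)\|_{HS}^2\ \ge\ 2\,\mathbb E|u(G)|^2-\operatorname{tr}J^2 .$$
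Therefore $\operatorname{tr}(M-M^2)\le4\theta-\frac12\operatorname{tr}M'$. By (2.1), $\int_0^N\theta=O(k)$, which bounds the first term of the lemma. Finally, $M'\le2(M-M^2)$, so $\|M'\|\le4\operatorname{tr}(M-M^2)-\operatorname{tr}M'$. ∎

Resonance makes the fine scales of $P$ nearly orthogonal to the coarse scales of $P'$.

**Lemma 2.3 (Duality)** *We have*
$$\int_0^N\operatorname{tr}_+\big(M(N-a)+M_{B_tZ'}(a)-\mathrm{Id}\big)\,da=O(k).$$

**Proof** Let $\chi\ge0$ be Schwartz, with integral one and spectrum in the unit ball. Let $\Psi$ be the law of $Z+Z_1$ convolved with $\tau^D\chi(\tau\cdot)$. Lemma 1.4 gives $\|\Psi\|_2^2\ge L^{-O(1)}\tau^{D/2}$. Let $U$ and $V$ have densities proportional to $|\Psi(x)|^2$ and $|\widehat\Psi(\tau y)|^2$, and be independent of $Z,Z'$.

We first prove the uncertainty principle
$$M_U(N-a)+M_V(a)\ge\mathrm{Id}.\tag{2.2}$$
After rescaling, it concerns the densities $|\Psi|^2$ and $|\widehat\Psi|^2$, each normalized and smoothed by a Gaussian of variance $\frac12$. These are the marginals of
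$$p(x,\xi)=c\,\Big|\int\Psi(y)e^{-|y-x|^2/2-iy\cdot\xi}dy\Big|^2=e^{-|x|^2}|F(x-i\xi)|^2,$$
where $F$ is entire. For a unit vector $v$, let $\nabla_v=(v\cdot\nabla_x,v\cdot\nabla_\xi)$. Almost everywhere, $\nabla_v\cdot\nabla_vp=|\nabla_vp|^2/p-2p$. Integrating gives Carlen's identity $\int|\nabla_vp|^2/p=2$ [C]. Taking marginals decreases Fisher information, and (2.2) follows.

Next we locate $U$ and $V$. By the rapid decay of $\chi$, with probability at least $1-1/L$ the vector $U$ lies within $L^{1/D}/\tau$ of $H+H$.

The density of $V$ is at most $L^{O(1)}\tau^{D/2}\widehat Z(\tau y)^4$, and it is supported in the unit ball. Let $\Omega$ be the set of $y$ in a suitable bounded ball with $\widehat Z(\tau y)\ge L^{-C}$, for a large absolute $C$. By Lemma 1.2, $\mathbb P(V\notin\Omega)\le1/(2L)$.

Any subset of $\Omega$ which contains $V$ with probability at least $1/(2L)$ meets at least $L^{-O(1)}\tau^{D/2}$ cubes of side $1/\tau$. By resonance, so does $\Omega\cap B_tH'$. Apply Lemma 1.5 repeatedly, removing the cubes it supplies. After $L^{O(1)}$ steps, we find that with probability at least $1-1/L$ the vector $V$ lies within distance $\lesssim1/\tau$ of a union of $L^{O(1)}$ translates of $B_tH'$.

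The exceptional events contribute a bounded amount of entropy, since $U$ and $V$ have bounded variance. Lemma 1.4 and Plünnecke's inequality now give
$$h(U+Z;N),\ h(V+B_tZ';N)\le\tfrac D2N+O(k).$$
By (2.2), the matrix $M_{U+Z}(N-a)+M_{V+B_tZ'}(a)-\mathrm{Id}$ is nonnegative. Its trace has integral $O(k)$ over $[0,N]$, and it dominates the matrix in the statement. ∎

We regard $d\times d$ matrices as acting on the middle $d$ coordinates of $\mathbb R^D$.

**Lemma 2.4 (Orientation)** *Let $D\le n\le N$, let $\bar\Gamma$ be the average of $\Gamma_n$ over $P$, and let $B$ be $\mathrm{Id}$ or $B_t$. Then*
$$\operatorname{tr}_+\Big(\bar\Gamma-\frac1n\int_{n/10}^{9n/10}M_{BZ}\Big)=O(1+k/n),\qquad\operatorname{tr}\bar\Gamma\ge0.35\,d-O(k/n).$$
*The same holds for $P'$.*

**Proof** Let $X$ have law $\mu|_P/\mu(P)$ and be independent of $Z$. By orthogonality of conditional expectation, $\mathbb E\,\Gamma(X,a)-M_X(a)$ is nonnegative. Verdú's mismatched estimation formula [V] says that the integral of its trace is the relative entropy $\log(1/\mu(P))\le k$. The second claim follows, since $h(X;0.9n)\ge0.45dn-O(k)$ and $h(X;0.1n)\le0.1dn+O(k)$.

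For the first claim, round $q(X)$ to a multiple $\bar q$ of $e^{-n}$, and put $Y=(0,\sqrt2\,\bar qX,0)$. We pass from $M_X$ to $M_{BZ}$ in three steps, each costing $O(n+k)$ in $\operatorname{tr}_+$ of the integral.

First replace $M_X$ by $M_{X|\bar q}$, at cost $\mathbb I(X;\bar q)=O(n)$. Next replace it by $M_{Y|\bar q}$. For each value of $\bar q$ this shifts $a$ by at most $2$, and so costs $O(D)$.

Finally, $M_{Y|\bar q}\le M_{Y+BZ}$, and $M_{Y+BZ}\ge M_{BZ}$. The vector $Y+BZ$ lies within distance $\lesssim e^{-n}$ of a translate of $H+H$ plus a bounded subset of a plane. Lemma 1.4 therefore gives $h(Y+BZ;n)-h(BZ;n)\le2n+O(k)$. This bounds the cost of the last step. ∎

We now show that the coarse scales of $P$ cannot match its fine scales under many different shifts.

**Lemma 2.5 (One range of scales)** *There is an absolute $C_2$ with the following property. Let $n\in\mathcal N$ with $n\ge C_2k/d$, and let $0\le u\le n/100$. Let $S\subset[n,1.01n]\cap[0,N]$ be $1$-separated with $m\ge2$ elements. Put*
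$$\kappa=\int_u^{n-u}\|M'\|\,da+\max_{l\in S}\int_u^{l-u}\|M(a)-M(N-l+a)\|\,da .$$
*Then $dm=O(\kappa)$.*

**Proof** Let $l_0=\min S$ and $v_0=\max S-l_0$, so that $m-1\le v_0\le n/100$. Define
$$\mathcal P=\big(S-l_0+[0,1]\big)\cap[0,v_0].$$
This set contains $v_0$ and has measure at least $m-1$. For $v\in\mathcal P$, the triangle inequality gives $\int\|M(a+v)-M(a)\|\,da\le3\kappa$, where we integrate over $a$ with $a,a+v\in[0.05n,0.98n]$.

Kneser's inequality [Kn] says that on a circle, the sum of two nonempty compact sets is either everything or has measure at least the sum of their measures. Hence every residue modulo $v_0$ is a sum of $O(v_0/m)$ elements of $\mathcal P$. Subtracting $v_0$ whenever possible, we reach any point of $[0,v_0)$ by $O(v_0/m)$ moves within $[0,2v_0]$. Further moves by $v_0$ reach any shift up to $0.9n$, using $O(n/m)$ moves in all.

Let $\Pi$ be the average of $M$ over $[0.05n,0.95n]$. We conclude that
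$$\int_{0.05n}^{0.95n}\|M(a)-\Pi\|\,da=O(\kappa n/m).$$
Using $l_0$ once more, we also get
$$\int_{0.1n}^{0.9n}\|M(N-a)-\Pi\|\,da=O(\kappa n/m).$$

Put $\eta=\kappa/m+k/n+1$. Lemma 2.2 gives $\operatorname{tr}(\Pi-\Pi^2)=O(\eta)$. Let $\bar\Gamma'$ be the average of $\Gamma_n$ over $P'$. Lemmas 2.3 and 2.4 give
$$\operatorname{tr}_+(\bar\Gamma-0.8\,\Pi)=O(\eta),\qquad\operatorname{tr}_+\big(\bar\Gamma'-0.8(\mathrm{Id}-\Pi)\big)=O(\eta).$$
Since $R$ is large, $n_*\le n\le2\log R$. So hypothesis (I) gives $\|\bar\Gamma-\bar\Gamma'\|\le d/10$. Consequently
$$\operatorname{tr}\bar\Gamma=\operatorname{tr}\bar\Gamma(\mathrm{Id}-\Pi)+\operatorname{tr}\bar\Gamma'\Pi+\operatorname{tr}(\bar\Gamma-\bar\Gamma')\Pi\le O(\eta)+d/10 .$$
Comparing with Lemma 2.4 gives $d=O(\eta)$. If $C_2$ and $d_0$ are large enough, this forces $d=O(\kappa/m)$. ∎

**Proof of Proposition 2.1 in case (I)** It suffices to show that any $e^{-N}$-separated set $\Lambda'\subset\Lambda$ of diameter less than $1$ has at most $L^{O(1/d)}$ elements. With $G_1$ a further independent Gaussian, define for $\rho\in\Lambda'$
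$$W_\rho=Z_1+\rho Z+e^{-N}G_1,$$
$$e_\rho(a)=\operatorname{tr}(M-M_{Z|W_\rho})(a)+\operatorname{tr}(M_{W_\rho}-M)(N-a).$$
Both matrices here are nonnegative. By (2.1) and the definition of $\Lambda$,
$$\mathbb I(Z;W_\rho)=h(Z_1+\rho Z;N)-h(Z;N)=O(k),$$
and likewise $h(W_\rho;N)-h(Z;N)=O(k)$. Hence $\int_0^Ne_\rho=O(k)$.

Cut $[0,N]$ at the points of $\mathcal N$ into $O(\log N)$ intervals. Round the integral of $e_\rho$ over each interval up to an integer. There are $R^{o(1)}$ possible lists of integers, so we may assume that all $\rho\in\Lambda'$ give the same list.

For distinct $\rho,\rho'\in\Lambda'$, put $l=N+\log|\rho-\rho'|$, and let $\mathcal L\subset[0,N]$ be the set of these numbers. Since $W_{\rho'}=W_\rho+(\rho'-\rho)Z$,
$$M_{Z|W_\rho}(a)=M_{W_{\rho'}|W_\rho}(N-l+a)\le M_{W_{\rho'}}(N-l+a).$$
Thus $\operatorname{tr}_+(M(a)-M(N-l+a))\le e_\rho(a)+e_{\rho'}(l-a)$ for $0\le a\le l$. Define
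$$F(u)=\int_0^u\operatorname{tr}\big(M(N-a)-M(a)\big)\,da .$$
By (2.1), $F\le O(k)$ on $[0,N]$. Using $\|\cdot\|=2\operatorname{tr}_+-\operatorname{tr}$, we obtain
$$\int_u^{l-u}\|M(a)-M(N-l+a)\|\,da\le F(l-u)-F(u)+2\int_u^{l-u}(e_\rho+e_{\rho'}).\tag{2.3}$$

For $n\in\mathcal N$, choose a maximal $1$-separated subset $S_n$ of $\mathcal L\cap[n,1.01n]$. Consider those $n\ge C_2k/d$ for which $\#S_n\ge2$ and whose exponent, as a power of $1.01$, lies in a fixed residue class modulo $500$. List them as $n_1<n_2<\cdots$.

Starting from $u_0=0$, apply Lemma 2.5 to $S_{n_j}$ with $u=u_{j-1}$. Let $l_j$ attain the maximum there, and set $u_j=l_j-u_{j-1}$. Then $u_j\le n_{j+1}/100$, so we can continue.

The intervals $[u_{j-1},u_j]$ do not overlap, and each interval of our partition meets at most three of them. When we sum (2.3) over $j$, the terms in $F$ telescope, and the terms in $e_\rho$ contribute $O(k)$. With Lemma 2.2, this yields $\sum_j\#S_{n_j}=O(k/d)$.

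Summing over residue classes and restoring the omitted $n$, we see that $\mathcal L$ meets only $m=O(k/d)$ intervals $[i,i+1)$ with $i$ an integer. Then $\#\Lambda'\le3^m$. Indeed, cutting $\Lambda'$ into three intervals removes the largest such $i$, and we may induct. ∎

## §3 Returning to distances

Fix a sufficiently small absolute $\epsilon>0$. Then choose $d_0$ so large that the exponents $O(1/d)$ below are less than $\epsilon$.

**Lemma 3.1 (Few resonances)** *For any two $K$-pieces in $A$, and any $|t|\le2d$,*
$$\int_{|\tau|\lesssim R}\beta(\tau)^{1/4}d\tau\le K^{\epsilon}.$$
*The part of this integral where $\beta<1/K$ is at most $K^{-1/5}$.*

**Proof** Suppose the pieces are $L$-resonant at $\tau_0$ and at $\tau\sim\tau_0$. By Lemma 1.6, $\tau/\tau_0$ belongs to the set in Proposition 2.1, with $L^{O(1)}$ in place of $L$. Summing over dyadic ranges of $\tau_0$, we find that $\{|\tau|\lesssim R:\beta(\tau)\ge1/L\}$ has measure at most $L^{O(1/d)}$ for every $L\ge K$. Now sum over dyadic $L$. ∎

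The next lemma uses the fact that lifted points lie on a cone. It supplies the factor $r$ in (1.1).

**Lemma 3.2 (Growth)** *Let $E\subset A$ be a disjoint union of $K$-pieces $P_i$ with lifts $q_i$. Lift $E$ by $\rho_iq_i$ on $P_i$, for any numbers $\rho_i\sim1$. Then*
$$\mu(E)^4c_r(Z)\lesssim K^\epsilon r\omega(r)\qquad(\delta\le r\le1).$$

**Proof** We must bound the measure of the quadruples in $E^4$ with $|\tilde x_1-\tilde x_2+\tilde x_3-\tilde x_4|\lesssim r$. Given the first three points, $x_4$ lies in a set of measure $\lesssim\omega(r)$. Since $[\tilde x,\tilde x]_0=0$, the first three points satisfy
$$\big|[\tilde x_1,\tilde x_3]_0-[\tilde x_1,\tilde x_2]_0-[\tilde x_2,\tilde x_3]_0\big|\lesssim r .$$
Majorize this condition by a Fejér kernel and fix $x_2$. The last two terms become unimodular coefficients in $x_1$ and $x_3$. By Lemma 1.3, the measure of these triples is
$$\lesssim r\sum_{i,j}\mu(P_i)\mu(P_j)\int_{|\tau|\lesssim1/r}\beta_{ij}(\tau\rho_i\rho_j)^{1/4}d\tau,$$
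where $\beta_{ij}$ is formed with $t=0$. Apply Lemma 3.1. ∎

We can now improve the pieces, by rescaling their lifts until their resonances coincide.

**Lemma 3.3 (Aligning lifts)** *Let $E,E'\subset A$ each be a disjoint union of $K$-pieces. Suppose $|\mathcal D(f,g)|\ge K^{-\epsilon}$ for some $|f|\le1_E$ and $|g|\le1_{E'}$. Then $E$ contains a $K^{O(\epsilon)}$-piece.*

**Proof** Call the pieces $P_i$ and $P_j'$, and their measures $\mu_i$ and $\mu_j'$. Put
$$m_{ij}=\mathcal D(f1_{P_i},g1_{P_j'})/(\mu_i\mu_j').$$
Call $(i,j)$ an edge if the two pieces are $K$-resonant at some $\tau_{ij}\in[R/8,2R]$. By Lemmas 1.3 and 3.1, $|m_{ij}|\lesssim K^\epsilon$ always, and $|m_{ij}|\lesssim K^{-1/5}$ off the edges.

Let $a_{ij}=m_{ij}$ on edges and $a_{ij}=0$ otherwise. Two applications of Cauchy–Schwarz give
$$\sum_{i,j,i_0,j_0}\mu_i\mu_j'\mu_{i_0}\mu_{j_0}'\,a_{ij}\,\overline{a_{ij_0}}\,\overline{a_{i_0j}}\,a_{i_0j_0}\gtrsim K^{-4\epsilon}.$$
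So for some edge $(i_0,j_0)$,
$$\Big|\sum_{i,j}\mu_i\mu_j'\,a_{ij}\,\overline{a_{ij_0}}\,\overline{a_{i_0j}}\Big|\gtrsim K^{-5\epsilon}.$$
Keep only those $i$ for which $(i,j_0)$ is an edge, and those $j$ for which $(i_0,j)$ is an edge. Absorb the last two factors into $f$ and $g$ and normalize. We obtain $f_1,g_1$, bounded by $1$ and supported on the retained pieces, with $|\mathcal D(f_1,g_1)|\gtrsim K^{-7\epsilon}$.

Multiply the lifts of the retained pieces by
$$\rho_i=\tau_{ij_0}/R,\qquad\rho_j'=\tau_{i_0j}/\tau_{i_0j_0}.$$
For the two unions with these lifts, Lemma 1.3 gives
$$K^{-7\epsilon}\lesssim\int_{\tau\sim R}\mathcal B(\tau)\,d\tau,\qquad\mathcal B(\tau)\le\sum_{i,j}\mu_i\mu_j'\,\beta_{ij}(\tau\rho_i\rho_j')^{1/4}.$$
Let $\Sigma$ be the set of $\tau\sim R$ for which some $\beta_{ij}(\tau\rho_i\rho_j')$ is at least $1/K$. By Lemma 3.1, the integral of $\mathcal B$ off $\Sigma$ is $\lesssim K^{-1/5}$.

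For $\tau\in\Sigma$, choose such a pair $(i,j)$. Apply Lemma 1.6 first to $P_i$ and then to $P_{i_0}$. This gives
$$|(\tau/R)\rho_j'H_j'+H_{j_0}'|_\delta,\quad|\rho_j'H_j'+H_{j_0}'|_\delta\ \le K^{O(1)}R^{D/2}.$$
By Ruzsa's inequality, $|H_{j_0}'+(\tau/R)H_{j_0}'|_\delta\le K^{O(1)}R^{D/2}$. This condition no longer involves $i$ or $j$. Since $P'_{j_0}$ is resonant with $P_{i_0}$, Proposition 2.1 shows that $\Sigma$ has measure at most $K^\epsilon$.

Hence $\mathcal B(\tau)\gtrsim K^{-8\epsilon}$ for some $\tau\sim R$. Lemma 3.2 supplies the other hypothesis of Lemma 1.7, which we apply with $L=K^{9\epsilon}$. ∎

**Proof of Theorem 1.1** Let $C$ be a large absolute constant. For $K=2,4,8,\dots$ up to $R^C$, in this order, remove $K$-pieces from what remains of $A$ for as long as possible. Each stage ends, since each piece has measure at least $1/K$. Let $E_K$ be the union removed at stage $K$, and $E_\infty$ the final remainder. Then $E_K$ contains no $(K/2)$-piece, and $E_\infty$ contains no $(R^C/2)$-piece.

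With the lift $q=1$, every set satisfies $\mu(E)^4c_r(Z)\lesssim\omega(r)\le Rr\omega(r)$. If $|\mathcal D(f1_{E_\infty},g)|\ge1/R$, then Lemma 1.3 and Lemma 1.7 with $L=R^3$ would give an $R^{O(1)}$-piece in $E_\infty$. This is impossible when $C$ is large. Since $\mathcal D$ is symmetric, the terms involving $E_\infty$ contribute at most $2/R$.

If $K'\le K$, then $E_{K'}$ is also a union of $K$-pieces. As $\epsilon$ is small, a $K^{O(\epsilon)}$-piece is a $(K/2)$-piece. So Lemma 3.3 gives $|\mathcal D(f1_{E_K},g1_{E_{K'}})|\le K^{-\epsilon}$. Summing, and using (1.2),
$$|\mathcal D(f,g)|\lesssim(\log R)^2R^{-\epsilon(s-d/2)/2}.$$
Take $\gamma=\min\big(\frac12,\epsilon(s-d/2)/3\big)$. ∎

It remains to deduce the theorems of the introduction. Let $\nu$ be the image of $\mu|_A\times\mu|_A$ under $|x-y|^2$. Fix a nonnegative Schwartz function $\phi$ of integral one, positive on $[-1,1]$, with spectrum in $[-1,1]$. For $R$ a power of two, let $\nu_R$ be the convolution of $\nu$ with $R\phi(R\cdot)$.

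If a hypothesis of Theorem 1.1 holds for $R$, it holds for every $T\le R$. So the Littlewood–Paley part of $\nu$ at frequency $T\le R$ has supremum $\lesssim T^{-\gamma}$. By Bernstein's inequality,
$$\nu_R(t)\lesssim1,\qquad|\nu_R(t)-\nu_R(t')|\lesssim|t-t'|^\gamma,\tag{3.1}$$
uniformly in $R$. Also, for any fixed $\eta>0$, we have $\nu_R\lesssim_\eta1/R$ at distance more than $R^{-1+\eta}$ from the support of $\nu$.

**Proof of Theorem 0.1** Rescale $E$ into $[0,1]^d$. By Frostman's lemma, $E$ carries a probability measure with $\mu(B(x,r))\le C_0r^s$ for some $s>d/2$. Take $n_*=1$, and let $R$ be the least power of two with $R\ge\delta^{-4}$, where $\delta$ is as in the theorem.

The set $\mathcal N\cap[1,2\log R]$ has $J=O(\log\log R)$ elements. We have $\int\operatorname{tr}\Gamma_n\,d\mu\le d$ for each $n$. So $\sum_n\|\Gamma_n(x)\|\le2dJ$ on a set of measure at least $\frac12$. Sequences of matrices obeying this bound can be sorted into $C_d^J$ classes, each of diameter at most $d/10$ in every coordinate. Hence (I) holds on some $A\subset E$ with $\mu(A)\ge(\log R)^{-C}$.

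The integral of $\nu_R$ over $[-1,d+1]$ is $\gtrsim\mu(A)^2$. By (3.1), $\nu_R\gtrsim\mu(A)^2$ on an interval of length $\gtrsim\mu(A)^{2/\gamma}$. Every point of this interval is within $R^{-1/2}$ of a squared distance of $E$. Take square roots. ∎

**Proof of Theorem 0.2** Let $\mu$ be normalized counting measure on the $n$ points, and $A=[0,1]^d$. Let $R$ be the largest power of two with $R^s\le n$. Then (II) holds. By (3.1), every interval of length $1/R$ contains the squared distances of $\lesssim n^{2-1/s}$ pairs. Taking $s$ close to $d/2$ proves (i).

For (ii), rescale the part of the set in a cube of side $2t$ into $[0,1]^d$, so that $n\sim t^d$. At each fixed scale, $\mu$ is comparable to Lebesgue measure once $t$ is large. Hence $\nu([\frac14-h,\frac14+h])\gtrsim h$ for every fixed small $h$, with a constant independent of $h$. By (3.1), $\nu_R\gtrsim1$ on a fixed neighborhood of $\frac14$.

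Every point of this neighborhood is therefore within $R^{-1+\eta}$ of a squared distance. Undoing the scaling, the distances near $t$ have gaps $\lesssim t^{1-(1-\eta)d/s}$. Take $s$ close to $d/2$ and $\eta$ small. ∎

**Proof of Theorem 0.3** By Egorov's theorem, there are a set $A\subset E$ of positive measure and a number $n_*$ for which (I) holds for every $R$. By (3.1), the nonzero measure $\nu$ has a Hölder continuous density. Its support therefore contains an interval, and that support consists of squared distances of $E$. ∎
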